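\documentclass[10pt, reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[White noise, KdV, and Darboux transformations]
{White noise for KdV on the line\\ via Darboux transformations}
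\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Killip, Murphy, and Visan that KdV
defines a measure-preserving flow on white noise on the line.  The Weyl
function of white noise at a complex energy is a Langevin process in
equilibrium.  Its reversibility shows that the associated Darboux
transformation preserves white noise.  These transformations commute, and
their iterates converge to the KdV flow.  The argument needs no finite-volume
approximation, resolvent estimates, or multiscale analysis.
\end{abstract}

\maketitle

\section{Introduction}

White noise is the Gaussian measure formally attached to the conservation of
$\int q^2$ by the Korteweg--de Vries equation
\begin{equation}\label{KdV}
\partial_t q=-q'''+6qq'.
\end{equation}
On the circle, its invariance was proved by Quastel and Valk\'o \cite{QV} and
by Oh \cite{Oh}.  On the line, samples are not only rough but also fail to
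decay, and the main difficulty is to construct the dynamics at all.  This was
achieved by Killip, Murphy, and Visan \cite{KMV}.  The purpose of this paper is
to give a simpler proof of their result.

\begin{maintheorem}
Equation \eqref{KdV}, posed on $\R$ with white noise initial data, defines a
one-parameter group of transformations that preserve white noise measure.
\end{maintheorem}

Since white noise cannot be squared, this statement must be interpreted.  In
\cite{KMV} it stands for three assertions about the $\cH_k$ flows
\begin{equation}\label{Hk}
\partial_t q=\Re\bigl\{16k^5g'+4k^2q'\bigr\},
\end{equation}
where $k$ is complex and $g$ is the diagonal Green's function of
$-\partial^2+q+k^2$.  First, the solutions of \eqref{Hk} with white noise data
converge as $k\to\infty$, and the limit is a white noise at each time.  Second,
the limit solves KdV in an intrinsic sense, expressed through its Green's
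function.  Third, the limiting dynamics induces a strongly continuous unitary
group.  These are Theorem~7.1 and Corollaries~7.4 and~7.5 of \cite{KMV}.  We
prove all three, as Theorem~\ref{T:main} and Corollaries~\ref{C:green}
and~\ref{C:group}.  The convergence comes with a rate, and with the weight
$\langle x\rangle^{-2}$ in place of $\langle x\rangle^{-\beta}$, $\beta>24$.

The proof in \cite{KMV} solves \eqref{Hk} on tori, shows invariance there,
bounds the resolvent uniformly in the period by a multiscale analysis, and then
sends the period, and afterwards $k$, to infinity.  We know of no other proof.
Forlano, Killip, and Visan \cite{FKV} avoid multiscale analysis for the Gibbs
measures of mKdV, but they rely on the Dirac structure of its Lax operator, and
the resulting measures for KdV are singular to white noise.  Zhang and Liu
\cite{ZL} prove that the flow is mixing, taking its construction from
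\cite{KMV}.  Kong, Kotani, and Zhang \cite{KKZ} construct KdV flows from Weyl
functions for certain smooth unbounded data; they discuss white noise as a case
not yet covered by their method.

We replace differential equations by explicit maps, defined directly on the
line.  For $\Im z>0$, let $m_z$ be the solution of $m'+m^2=q+z$ that stays in
the upper half-plane, and put
\begin{equation}\label{Bz}
B_zq=q-2u_z', \qquad u_z=\frac{\Im z}{\Im m_z}.
\end{equation}
This is a Darboux transformation at $z$ followed by one at $\bar z$.  The proof
rests on three facts.

The first is that $B_z$ preserves white noise.  Indeed, as a function of $x$,
$\sqrt{u_z}$ is the position of a particle in a confining potential, in
equilibrium with a heat bath.  Such a process is reversible, and reversing it
exchanges $q$ and $B_zq$.  The Gibbs law of the particle also supplies all the
bounds that we need on Weyl and Green's functions.

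The second is that the maps $B_z$ commute with one another and with
translations.  When two commuting measure-preserving maps are iterated, their
discrepancy in $L^p$ grows at most linearly.  Thus consistency of a
time-stepping scheme built from these maps implies its convergence, with no
stability estimate.

The third is consistency.  Up to a translation, $B_{k^2}$ is a step of length
$\frac16\Re k^{-3}$ for KdV when $k$ is large.  Likewise, $B_\zeta B_z^{-1}$ is
a step for \eqref{Hk}, for suitable $z$ and $\zeta$ close to $k^2$.

Several ingredients have a history.  The algebra of Darboux and B\"acklund
transformations, including their permutability, is classical \cite{Crum,WE}, as
is the passage from KdV to mKdV through the Riccati equation \cite{Miura}.  The
idea that these transformations generate the KdV flows, with $g'$ as their
infinitesimal form, is found in McKean's theory of addition \cite{McKean}; see
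also Kotani \cite{Kotani}.  The Riccati diffusion goes back to
\cite{FL,Halperin}.  A closed formula for its stationary density at complex
energy was given by Fyodorov \cite{Fyodorov}, and we claim no novelty for that
density.  On the circle and at real energy, the Riccati map was combined with a
Cameron--Martin computation in \cite{CM}; see also \cite{QV}.  Deducing
invariance from reversibility is the mechanism of Burke's theorem; see
O'Connell and Yor \cite{OY} for Brownian versions, and Croydon and Sasada
\cite{CS} for discrete KdV and Toda systems.  In \cite{ZL}, double commutation
at a real eigenvalue is shown, using localization, to preserve a marked version
of white noise measure.  Finally, the use of commutativity to compare
approximate flows, with the discrepancy measured through a better unknown than
$q$, is the method of Killip and Visan \cite{KV}.  Its combination with
invariance of the measure, and our uses of Lemmas~\ref{L:soft}
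and~\ref{L:Kolm}, follow \cite{KMV}.  What appears to be new is the invariance
of white noise under \eqref{Bz} and the construction of the dynamics from it.

Section~\ref{S:prelim} fixes notation.  Section~\ref{S:Darboux} proves that the
maps $B_z$ preserve white noise and commute, and Section~\ref{S:flows} turns
commuting maps into flows.  Section~\ref{S:Hk} treats \eqref{Hk} and
Section~\ref{S:KdV} treats \eqref{KdV}.  Section~\ref{S:Hk} and
Proposition~\ref{P:Vk} serve only to exhibit the KdV flow as the limit of the
$\cH_k$ flows; its construction and the two corollaries do not use them.  No
result of \cite{KMV} enters any proof.

\section{Notation and preliminaries}\label{S:prelim}

Primes and $\partial$ denote derivatives in $x$.  We write
$\langle x\rangle=\sqrt{1+x^2}$, $\tau_af=f(\cdot+a)$, $Rf=f(-\,\cdot)$, and
$\C_+=\{\Im z>0\}$.  Let $X^s$ and $W$ be the Hilbert spaces of complex,
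respectively real, distributions with norms
\[
\|f\|_{X^s}=\|\langle x\rangle^{-1}f\|_{H^s(\R)}
\qtq{and}
\|f\|_W=\|\langle x\rangle^{-2}f\|_{H^{-1}(\R)}.
\]
Translations act strongly continuously on these spaces, and
$\partial:X^s\to X^{s-1}$ is bounded.

Throughout, $2\le p<\infty$ is arbitrary and constants may depend on it.  We
write $L^p(Z)$ for the space of $Z$-valued random variables with finite $p$th
moment, and abbreviate
\[
\|f\|_p=\|f\|_{L^p(X^{-9})}.
\]
The index $9$ just accommodates all the derivatives that will occur.  For a
random function or distribution $f$, we write
\begin{align*}
f&=O(\eps) &&\text{if}\quad \operatorname*{ess\,sup}_{x\in\R}\E|f(x)|^p\lesssim\eps^p
\quad\text{for every }p,\\
f&=O_j(\eps) &&\text{if}\quad \|f\|_{L^p(X^{-j})}\lesssim\eps
\quad\text{for every }p.
\end{align*}
H\"older's inequality gives $O(\eps)O(\eta)=O(\eps\eta)$, and Minkowski's gives
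$\partial^jO(\eps)=O_j(\eps)$ for $j\geq0$.  By Taylor's formula,
\begin{equation}\label{Taylor}
\tau_af=\sum_{0\le j<\ell}\frac{(a\partial)^j}{j!}f+O_\ell(|a|^\ell)
\qtq{whenever} f=O(1).
\end{equation}

Fix $0<\delta\le\frac\pi8$.  We call $k\in\C$ \emph{admissible} if
$\kappa:=|k|\ge2$ and $\delta\le\arg k\le\frac\pi2-\delta$.

\subsection{Probabilistic preliminaries}
A \emph{white noise} is a real centered Gaussian random distribution $q$ with
$\E\langle q,\varphi\rangle^2=\|\varphi\|_{L^2}^2$ for real test functions
$\varphi$.  The operator $(1-\partial^2)^{-3/8}\langle x\rangle^{-1}$ is
Hilbert--Schmidt, so $\|q\|_{X^{-3/4}}$ has moments of all orders.  We regard
the law $\mu$ of $q$ as a Borel measure on $W$.  It is invariant under $\tau_a$
and $R$.  When several white noises appear together, their joint law is
arbitrary.  Functions on $W$ are treated as random variables on $(W,\mu)$.

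\begin{lemma}\label{L:soft}
Let $Z$ be a separable Banach space, $F\in L^p(\mu;Z)$, and $\eps>0$.  There is
a constant $C$ such that all white noises $q_0,q_1$ satisfy
\[
\|F(q_1)-F(q_0)\|_{L^p(Z)}\le\eps+C\|q_1-q_0\|_{L^p(W)}.
\]
\end{lemma}

\begin{proof}
Approximate $F$ within $\eps/2$ in $L^p(\mu;Z)$ by a bounded Lipschitz function.
\end{proof}

We use Kolmogorov's criterion in the following form; see
\cite[Theorem~I.2.1]{RY}.

\begin{lemma}\label{L:Kolm}
Suppose that $\|f(t)-f(s)\|_{L^p(Z)}\le A|t-s|^\gamma$ for $s,t\in[-T,T]$, where
$\gamma p>1$.  Then $f$ has a continuous version, and this satisfies
$\E\sup_{|t|\le T}\|f(t)-f(0)\|_Z^p\lesssim_{\gamma,T}A^p$.
\end{lemma}

\subsection{Weyl functions and the diagonal Green's function}
Let $q\in H^{-1}_{\rm loc}$, possibly complex, and let $z\in\C$.  A
\emph{solution at $(q,z)$} is a function $y\in L^2_{\rm loc}(\R)$ such that
\begin{equation}\label{Ric}
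y'+y^2=q+z.
\end{equation}
Then $\psi_y=\exp\int_0^xy$ solves $-\psi''+q\psi=-z\psi$.  This equation can be
written $(\partial+y)(\partial-y)\psi=0$, so its $H^1_{\rm loc}$ solutions form
a two-dimensional space.

If $f$ and $y$ are solutions at $(q,z)$ and $(q,\zeta)$, then $w=f-y$ obeys
\begin{equation}\label{diff}
w'=z-\zeta-(f+y)w.
\end{equation}
Hence $w$ is continuous, and therefore in $H^1_{\rm loc}$.  Ordinary calculus
thus applies to differences of solutions, however rough $q$ may be.

If $y_0,y_1$ are solutions at $(q_0,z)$ and $(q_1,z)$ with $q_0,q_1$ real, then
$L^1\subset H^{-1}$ gives
\begin{equation}\label{Miura}
\|q_1-q_0\|_W\lesssim\|y_1-y_0\|_{X^0}\bigl(1+\|y_1+y_0\|_{X^0}\bigr).
\end{equation}

\begin{definition}
A \emph{Weyl pair} for $q\in W$ at $z\in\C_+$ consists of solutions
$m,n\in X^0$ at $(q,z)$ with $\Im m\ge0\ge\Im n$.
\end{definition}

\begin{lemma}\label{L:Weyl}
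There is at most one Weyl pair for $q$ at $z$.  It satisfies $\Im m>0>\Im n$
everywhere.  The function $\psi_m$ is square integrable at $-\infty$ but not at
$+\infty$, and the opposite holds for $\psi_n$.
\end{lemma}

\begin{proof}
Put $b=\Im m$ and $\sigma=\Im z$.  Then $b'=\sigma-2b\Re m$, that is,
\begin{equation}\label{flux}
(b|\psi_m|^2)'=\sigma|\psi_m|^2.
\end{equation}
So the nonnegative function $b|\psi_m|^2$ is strictly increasing.  It follows
that $b>0$, that $\psi_m\in L^2(-\infty,0)$, and that
\begin{equation}\label{growth}
b(0)+\sigma\int_0^x|\psi_m|^2=b(x)|\psi_m(x)|^2=b(0)\exp\int_0^x\frac\sigma b.
\end{equation}
This diverges as $x\to\infty$, because H\"older's inequality gives
\[
\infty=\int_0^\infty\langle x\rangle^{-2/3}\,dx
\le\|b\|_{X^0}^{2/3}\Bigl(\int_0^\infty\frac{dx}b\Bigr)^{2/3}.
\]
The same argument applies to $n$.  Thus the solutions that are square
integrable at $-\infty$ are exactly the multiples of $\psi_m$.  This determines
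$m$, and likewise $n$.
\end{proof}

We denote the Weyl pair by $m_z(q),n_z(q)$.  For fixed $z$, the triples
$(q,m,n)$ form a closed subset of $W\times X^0\times X^0$, whose projection to
$W$ is injective.  So $m_z$ and $n_z$ are Borel functions on a Borel subset of
$W$, by the Lusin--Souslin theorem \cite[\S15.A]{Kechris}.  By uniqueness they
commute with translations, and
\begin{equation}\label{reflect}
n_z(q)=-Rm_z(Rq).
\end{equation}
By Lemma~\ref{L:Weyl}, the equation $(-\partial^2+q+z)\Psi=\delta_x$ has exactly
one solution in $L^2\cap H^1_{\rm loc}$: a multiple of $\psi_m$ to the left of
$x$ and of $\psi_n$ to the right.  Its value at $x$ is the diagonal Green's
function
\[
g_z=\frac1{m_z-n_z}.
\]
We define $m_{\bar z}$, $n_{\bar z}$, and $g_{\bar z}$ by complex conjugation.

\section{Invariance of white noise under Darboux transformations}\label{S:Darboux}

Fix $z\in\C_+$ and put $\sigma=\Im z$.  We parametrize $\C_+$ by
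\[
M(r,v)=\frac{r^2}2+\frac vr+\frac{i\sigma}{r^2},\qquad r>0,\quad v\in\R,
\]
so that $r^2=\sigma/\Im M$.  We also define
\[
\cE(r,v)=\frac{v^2}2+U(r),\qquad
U(r)=\frac{r^6}{24}+\frac{\sigma^2}{2r^2}-\frac{r^2\Re z}2 .
\]
The sublevel sets of $\cE$ are compact in $(0,\infty)\times\R$.  Let $\rho$ be
the probability measure proportional to $e^{-4\cE}\,dr\,dv$.  Under $\rho$, the
variables $v$, $r$, and $1/r$ have moments of all orders.

\begin{theorem}\label{T:Burke}
A white noise $q$ almost surely has a Weyl pair at $z$.  For each $x$, the law
of $m_z(x)$ is that of $M$ under $\rho$.  Moreover, $B_zq$, defined by
\eqref{Bz}, is a white noise.
\end{theorem}

\begin{proof}
Let $Q$ be a Brownian motion on $[0,\infty)$, and choose $(r(0),v(0))$ with law
$\rho$, independently of $Q$.  Solve $-\psi''+Q'\psi=-z\psi$ with $\psi(0)=1$
and $\psi'(0)=M(r(0),v(0))$.  This is a linear system for $(\psi,\psi'-Q\psi)$
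with continuous coefficients.  Since $(\Im\psi'\bar\psi)'=\sigma|\psi|^2$, the
function $m=\psi'/\psi$ is defined and lies in $\C_+$ for all $x\ge0$.

Write $m=M(r,v)$.  The imaginary and real parts of $dm=(z-m^2)\,dx+dQ$ become
\begin{equation}\label{Langevin}
r'=v,\qquad dv=-U'(r)\,dx+r\,dS,\qtq{where} S=Q-\int_0^x2rv.
\end{equation}
As $r$ is $C^1$, the integral $\int r\,dS$ is defined pathwise and agrees with
It\^o's.  This is a Langevin equation with friction $2r^2$.

Fix $L>0$.  We claim that $r(x)$ and $r(L-x)$ have the same law as processes on
$[0,L]$.  For any continuous $S$, the substitution $\eta=v-rS$ turns the first
two equations in \eqref{Langevin} into the ordinary differential equation
\[
r'=\eta+rS,\qquad \eta'=-U'(r)-S(\eta+rS),
\]
which is divergence free.  So the triple $(r(0),v(0),S)$ determines the path.
Moreover, for fixed $S$, the map $(r(0),v(0))\mapsto(r(L),v(L))$ preserves area
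wherever it is defined.

Let $A_\Lambda$ be the set of triples for which the solution exists on $[0,L]$
with $\cE<\Lambda$ throughout.  The reversal
\[
\bigl(r(x),v(x),S(x)\bigr)\mapsto\bigl(r(L-x),\,-v(L-x),\,S(L)-S(L-x)\bigr)
\]
takes solutions to solutions, and so defines an involution of $A_\Lambda$.  Its
action on $S$ preserves Wiener measure.  Hence the involution preserves the
measure $\mathbf W$ on triples given by the product of Lebesgue measure and
Wiener measure.

Let $\mathbf P$ be the law of the random triple constructed above; it is carried
by $\bigcup_\Lambda A_\Lambda$.  Until $\cE$ reaches $\Lambda$, the drift $2rv$
is bounded.  Girsanov's theorem \cite[Ch.~VIII]{RY}, applied with the drift
stopped at that moment, shows that on $A_\Lambda$,
\[
\frac{d\mathbf P}{d\mathbf W}
=C\exp\Bigl\{-4\cE(0)-\int_0^L2rv\,dS-\int_0^L2r^2v^2\,dx\Bigr\}.
\]
Here $\cE(x)=\cE(r(x),v(x))$ and $C$ is the constant normalizing $\rho$.  By
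It\^o's formula, $d\cE=rv\,dS+\frac12r^2\,dx$.  Therefore
\[
\frac{d\mathbf P}{d\mathbf W}
=C\exp\Bigl\{-2\cE(0)-2\cE(L)+\int_0^L(r^2-2r^2v^2)\,dx\Bigr\}.
\]
This expression is unchanged by the reversal, which proves the claim.

In particular, $(r(L),-v(L))$ has law $\rho$, and hence so does $(r(L),v(L))$.
The Markov process $(r,v)$ is thus stationary.  Extend it to a stationary
process on $\R$; by the claim, $Rr$ has the same law as $r$.  Put $m=M(r,r')$
and
\begin{equation}\label{q from r}
q=m'+m^2-z=\frac{r''+U'(r)}r+(r^2)'.
\end{equation}
This process is stationary and equals $Q'$ on $(0,\infty)$, so it is a white
noise.  Also $m=O(1)$, so $m\in X^0$ almost surely.  Thus $\mu$-almost every
potential has the first member of a Weyl pair.  By reflection, it also has the
second.  Lemma~\ref{L:Weyl} now gives $m=m_z(q)$, and so $u_z(q)=r^2$.

Finally, replacing $r$ by $Rr$ on the right of \eqref{q from r} produces
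$R\bigl(q-2(r^2)'\bigr)=RB_zq$.  Hence $RB_zq$ is a white noise, and so is
$B_zq$.
\end{proof}

\begin{corollary}\label{C:moments}
For a white noise, $m_z$, $n_z$, $1/\Im m_z$, $1/\Im n_z$, and $g_z$ are $O(1)$,
locally uniformly in $z\in\C_+$.  Uniformly for $z=k^2$ with $k$ admissible,
\begin{equation}\label{large k}
\begin{gathered}
m_z=k+O(\kappa^{-1/2}),\qquad n_z=-k+O(\kappa^{-1/2}),\\
u_z=2\Re k+O(\kappa^{-1/2}),\qquad |g_z|\le1/\Im m_z=O(\kappa^{-1}).
\end{gathered}
\end{equation}
\end{corollary}

\begin{proof}
Write $z=k^2$ with $k=\alpha+i\gamma$ in the first quadrant.  In both regimes,
$\alpha\approx\gamma\approx\kappa\gtrsim1$.  Substituting $r^2=2\alpha s$ gives
$M=\alpha s+i\gamma/s+v/\sqrt{2\alpha s}$.  Under $\rho$, the variable $v$ is
centered Gaussian with variance $\frac14$, and $s$ has density proportional to
$s^{-1/2}e^{-\Theta(s)}$, where
\[
\Theta(s)=4U-\min4U=(s-1)^2\bigl[\tfrac43\alpha^3(s+2)+4\alpha\gamma^2/s\bigr].
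\]
We have $\Theta\approx\kappa^3(s-1)^2$ on $[\frac12,2]$ and
$\Theta\gtrsim\kappa^3(s+1/s)$ elsewhere.  It follows that
$\E|s^{\pm1}-1|^p\lesssim\kappa^{-3p/2}$.  Together with \eqref{reflect}, this
gives all the assertions.
\end{proof}

We turn to the algebra, beginning with the elementary Darboux step.

\begin{lemma}\label{L:step}
Let $f$ and $y$ be solutions at $(q,z)$ and $(q,\zeta)$, where $z,\zeta\in\C$,
and suppose that $w=f-y$ has no zeros.  Then
\begin{equation}\label{step}
\hat y:=y+\frac{w'}w=-f+\frac{z-\zeta}w
\end{equation}
is a solution at $(q-2f',\zeta)$.
\end{lemma}

\begin{proof}
The two expressions agree by \eqref{diff}.  Differentiating
$\hat y+f=(z-\zeta)/w$ gives
\[
(\hat y+f)'=-(\hat y+f)(\hat y-y)=f^2-\hat y^2-(z-\zeta).
\]
Now use $f^2=q+z-f'$.
\end{proof}

\begin{proposition}\label{P:algebra}
Let $z,\zeta\in\C_+$ be distinct, let $q$ be a white noise, and put $u=u_z(q)$.
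Let a tilde denote evaluation at $\tilde q=B_zq$.  The following hold almost
surely.

\noindent{\rm(a)} $\tilde n_z=\bar m_z-u$, and $B_z$ is invertible with
$B_z^{-1}=RB_zR$.

\noindent{\rm(b)} Let $y$ be $m_\zeta$ or $n_\zeta$, and define
\begin{equation}\label{D}
D=\zeta-z-u(y-m_z)=\zeta-\bar z-u(y-\bar m_z).
\end{equation}
Then
\begin{equation}\label{product}
D\cdot\bigl[\zeta-z+u(\tilde y-\tilde n_z)\bigr]=(\zeta-z)(\zeta-\bar z).
\end{equation}
In particular $D$ has no zeros, and
\begin{equation}\label{Mobius}
\tilde y-\tilde n_z=\frac{(\zeta-z)(y-\bar m_z)}D,\qquad
\tilde y-\overline{\tilde n_z}=\frac{(\zeta-\bar z)(y-m_z)}D.
\end{equation}

\noindent{\rm(c)} $B_\zeta B_zq=B_zB_\zeta q$.
\end{proposition}

\begin{proof}
Put $\nu=\bar m_z-u$.  Both $z-um_z$ and $z+u\nu$ are real.  This gives the
second equality in \eqref{D}.  It also shows that, when $D\neq0$ and $\nu$ is
written in place of $\tilde n_z$, each identity in \eqref{Mobius} is equivalent
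to \eqref{product}: multiply it by $uD$ and use \eqref{D}.

Take $y=n_\zeta$, allowing $\zeta=z$ for the moment.  Then
$\Im D=\Im\zeta-u\Im y>\Im\zeta$.  We apply Lemma~\ref{L:step} twice.  The step
with $f=m_z$ and $w_1=m_z-y$ sends $y$ to a solution $y_1$ at
$(q-2m_z',\zeta)$.  The step with the same $f$ sends $\bar m_z$ to $u-m_z$,
which is therefore a solution at $(q-2m_z',\bar z)$.  Next take $f=u-m_z$.  The
difference $w_2=f-y_1=D/w_1$ has no zeros, so $y_1$ is sent to
\[
y_2=\bar\nu+\frac{(\zeta-\bar z)(y-m_z)}D\in X^0,
\]
a solution at $(\tilde q,\zeta)$.  Thus \eqref{Mobius} holds with $y_2,\nu$ in
place of $\tilde y,\tilde n_z$.  As $|\zeta-z|<|\zeta-\bar z|$ and
$|y-\bar m_z|<|y-m_z|$, we obtain $|y_2-\nu|<|y_2-\bar\nu|$, which means that
$\Im y_2<0$.  Now $\tilde q$ is a white noise, so Lemma~\ref{L:Weyl} gives
$y_2=\tilde n_\zeta$.  The case $\zeta=z$ gives $\tilde n_z=\nu$, and (b)
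follows for $y=n_\zeta$.

By \eqref{reflect}, $m_z(R\tilde q)=-R\nu$, so $u_z(R\tilde q)=Ru$.  Hence
$B_zR\tilde q=R(\tilde q+2u')=Rq$.  Thus $RB_z$ is an involution, which
completes (a).

Apply \eqref{product}, with $y=n_\zeta$, to the white noise $R\tilde q$, whose
transform is $Rq$.  By \eqref{reflect}, the result is
\[
\bigl[\zeta-z+u(\tilde m_\zeta-\tilde n_z)\bigr]
\bigl[\zeta-z-u(m_\zeta-m_z)\bigr]=(\zeta-z)(\zeta-\bar z).
\]
This proves (b) for $y=m_\zeta$.

For (c), put $\Delta=\zeta-z$ and $d=m_\zeta-m_z$.  Subtracting the squared
moduli of the two identities in \eqref{Mobius}, with $y=m_\zeta$, gives
\[
\Im\tilde m_\zeta=\frac{|\Delta|^2-u_zu_\zeta|d|^2}{|\Delta-u_zd|^2}\,\Im m_\zeta,
\]
and therefore
\[
u_z+\tilde u_\zeta
=\frac{(u_z+u_\zeta)|\Delta|^2-2u_zu_\zeta\Re(\bar\Delta d)}{|\Delta|^2-u_zu_\zeta|d|^2}.
\]
The right side is symmetric in $z$ and $\zeta$, and
$B_\zeta B_zq=q-2(u_z+\tilde u_\zeta)'$.
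\end{proof}

Identifying maps that agree almost everywhere, we conclude that the
translations and the maps $B_z$ generate an abelian group $\cG$ of
$\mu$-preserving transformations of $W$.

\section{From commuting maps to flows}\label{S:flows}

We compare potentials through their Weyl functions.  A very weak norm suffices.

\begin{lemma}\label{L:invert}
Fix $\zeta\in\C_+$ and let $y$ be $m_\zeta$ or $n_\zeta$.  All white noises
$q_0,q_1$ satisfy
\[
\|y(q_1)-y(q_0)\|_{L^p(X^0)}+\|q_1-q_0\|_{L^p(W)}
\lesssim\|y(q_1)-y(q_0)\|_p^{1/37}.
\]
\end{lemma}

\begin{proof}
Since $y=O(1)$ and $y'=q+\zeta-y^2$, the quantity
$\|y\|_{X^{1/4}}\lesssim\|y\|_{X^0}+\|y'\|_{X^{-3/4}}$ has moments of all
orders.  Now use the interpolation inequality
$\|f\|_{X^0}\le\|f\|_{X^{-9}}^{1/37}\|f\|_{X^{1/4}}^{36/37}$, the bound
\eqref{Miura}, and H\"older's inequality.
\end{proof}

From now on, $N(q)$ denotes $n_\zeta(q)$ at the fixed point $\zeta=i$.

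\begin{definition}
A \emph{flow} is a family of $\mu$-preserving maps $\Phi_t:W\to W$, $t\in\R$,
such that $\Phi_0=\Id$, $\Phi_t\circ\Phi_s=\Phi_{t+s}$ almost everywhere for
each $s$ and $t$, and $t\mapsto\Phi_tq$ is continuous for almost every $q$.

A \emph{scheme} is a family $T_h\in\cG$ indexed by all sufficiently small
$h\in\{2^{-j}:j\ge1\}$.  A function $F:W\to X^{-9}$ has \emph{derivative}
$\dot F$ along the scheme if, for every $p$,
\[
\|F\|_p+\|\dot F\|_p<\infty\qtq{and}\|F\circ T_h-F-h\dot F\|_p=o(h)
\quad\text{as }h\to0.
\]
\end{definition}

\begin{proposition}\label{P:flow}
Suppose that $N$ has a derivative along a scheme $T_h$.  Then there is a flow
$\Phi_t$ such that $T_h^{\fl{t/h}}\to\Phi_t$ in $L^p(\mu;W)$ for all $t$ and
$p$.  If $F$ has a derivative along the scheme, then for each $t$,
\begin{equation}\label{FTC}
F\circ\Phi_t-F=\int_0^t\dot F\circ\Phi_s\,ds\quad\text{almost everywhere.}
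\end{equation}
\end{proposition}

\begin{proof}
Composition with an element of $\cG$ is an isometry of $L^p$.  Telescoping
therefore gives
\begin{equation}\label{sum}
\Bigl\|F\circ T_h^j-F-\int_0^{jh}\dot F\circ T_h^{\fl{s/h}}\,ds\Bigr\|_p
\le|j|\,o(h)\quad\text{uniformly in }j\in\Z.
\end{equation}
Taking $F=N$ and using Lemma~\ref{L:invert}, we find that
\begin{equation}\label{equi}
\|N\circ T_h^j-N\circ T_h^\ell\|_p\lesssim|jh-\ell h|,\qquad
\|T_h^j-T_h^\ell\|_{L^p(W)}\lesssim|jh-\ell h|^{1/37}.
\end{equation}

Let $h'\le h$ and put $S=T_{h'}^{h/h'}$.  By \eqref{equi} and
Lemma~\ref{L:soft}, $\|\dot N\circ T_{h'}^j-\dot N\|_p\to0$ as $h\to0$,
uniformly for $0\le jh'\le h$.  So \eqref{sum} shows that both $N\circ S$ and
$N\circ T_h$ equal $N+h\dot N+o(h)$, uniformly in $h'$.  Because $S$ and $T_h$
commute,
\[
N\circ S^{j+1}T_h^{\ell-j-1}-N\circ S^jT_h^{\ell-j}
=(N\circ S-N\circ T_h)\circ S^jT_h^{\ell-j-1}.
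\]
Summing in $j$ gives $\|N\circ S^\ell-N\circ T_h^\ell\|_p\le|\ell|\,o(h)$ for
all $\ell\in\Z$.  Take $\ell=\fl{t/h}$.  By \eqref{equi}, replacing $S^\ell$ by
$T_{h'}^{\fl{t/h'}}$ costs at most a multiple of $h$.  Thus
$N\circ T_h^{\fl{t/h}}$ is Cauchy.  By Lemma~\ref{L:invert}, $T_h^{\fl{t/h}}$
converges in $L^p(\mu;W)$ to a map $\Phi_t$, which necessarily preserves $\mu$.

By Lemma~\ref{L:soft},
\begin{equation}\label{all F}
F\circ T_h^{\fl{s/h}}\to F\circ\Phi_s\quad\text{in }L^p(\mu;Z),
\quad\text{for every }F\in L^p(\mu;Z).
\end{equation}
Hence \eqref{FTC} follows from \eqref{sum} by dominated convergence.  The choice
$F=\Phi_t$ in \eqref{all F} gives
\[
T_h^{\fl{t/h}+\fl{s/h}}
=\bigl(T_h^{\fl{t/h}}-\Phi_t\bigr)\circ T_h^{\fl{s/h}}+\Phi_t\circ T_h^{\fl{s/h}}
\to\Phi_t\circ\Phi_s.
\]
By \eqref{equi}, the left side also converges to $\Phi_{t+s}$.  Finally,
\eqref{equi} gives $\|\Phi_t-\Phi_s\|_{L^p(W)}\lesssim|t-s|^{1/37}$, so
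Lemma~\ref{L:Kolm} provides a version with continuous trajectories.
\end{proof}

\section{The \texorpdfstring{$\cH_k$}{Hk} flow on the line}\label{S:Hk}

In this section $k$ is admissible and fixed, and constants may depend on it.
Put
\[
\lambda=k^2,\qquad c=4\Re k^2,\qquad G(q)=\Re\{16k^5g_\lambda(q)\},
\]
so that \eqref{Hk} reads $\partial_tq=cq'+G(q)'$.  We use its Duhamel form.

\begin{definition}\label{D:white}
A \emph{white solution} of \eqref{Hk} is a jointly measurable $W$-valued process
$q(t)$, $t\in\R$, such that for each $t$, $q(t)$ is a white noise and
$q^\sharp(t):=\tau_{-ct}q(t)$ almost surely satisfies
\begin{equation}\label{Duhamel}
q^\sharp(t)=q(0)+\Bigl(\int_0^tG(q^\sharp(s))\,ds\Bigr)'.
\end{equation}
\end{definition}

\begin{theorem}\label{T:Hk}
There is a flow $\Phi^k_t$ such that $\Phi_t^kq^0$ is a white solution of
\eqref{Hk} whenever $q^0$ is a white noise.  Conversely, every white solution
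satisfies $q(t)=\Phi^k_tq(0)$ almost surely, for each $t$.
\end{theorem}

We first find how the Weyl functions move.  Let $y$ be $m_\zeta$ or $n_\zeta$,
with $\zeta\in\C_+\setminus\{\lambda\}$.  Put $g=g_\lambda$,
$w_1=m_\lambda-y$, $w_2=n_\lambda-y$, and
\[
J=J_\lambda=(w_1+w_2)g,\qquad K=w_1w_2g.
\]
By \eqref{diff}, $w_j'=\lambda-\zeta-w_j^2-2yw_j$.  As $g=1/(w_1-w_2)$, the
product rule gives
\begin{equation}\label{gJK}
g'=J+2yg,\qquad J'=2(\lambda-\zeta)g+2K,\qquad K'=(\lambda-\zeta)J-2yK.
\end{equation}
In particular, $J''+2yJ'=4(\lambda-\zeta)g'$.  All this holds equally with
$\bar\lambda$ in place of $\lambda$.  Therefore
\begin{equation}\label{Y}
Y[y]:=\frac{2k^5}{\lambda-\zeta}J_\lambda'+\frac{2\bar k^5}{\bar\lambda-\zeta}J_{\bar\lambda}'
\qtq{satisfies} Y=O(1),\quad Y'+2yY=G'.
\end{equation}
We define
\[
V_k=cN'+Y[N].
\]

\begin{lemma}\label{L:linear}
Let $\zeta\in\C_+$, let $y$ be $m_\zeta$ or $n_\zeta$, and let $0<h\le1$.
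Suppose that $q_0,q_1$ are white noises with $q_1-q_0=f'$.

\noindent{\rm(a)} If $f=O(h)$, then $y(q_1)-y(q_0)=O(h)$ and
$G(q_1)-G(q_0)=O(h)$.

\noindent{\rm(b)} If $f=hG(q_0)+O(h^2)$ and $\zeta\ne\lambda$, then
$y(q_1)-y(q_0)=hY[y](q_0)+O(h^2)$.  Moreover,
\begin{equation}\label{N step}
N(\tau_{ch}q_1)=N(q_0)+hV_k(q_0)+O_2(h^2).
\end{equation}
The constants depend on $q_0,q_1$ only through those in the hypotheses.
\end{lemma}

\begin{proof}
We treat $y=m_\zeta$; for $n_\zeta$, integrate from the right instead.  Write
$y_j=y(q_j)$ and $b_j=\Im y_j$.  For $s>0$, \eqref{growth} gives
\[
\Bigl|\exp\Bigl\{-\int_{x-s}^xy_j\Bigr\}\Bigr|
=\Bigl(\frac{b_j(x)}{b_j(x-s)}\Bigr)^{1/2}
\exp\Bigl\{-\frac{\Im\zeta}2\int_{x-s}^x\frac1{b_j}\Bigr\}.
\]
The last factor is at most $1$.  It is also at most a constant times
$(\int_{x-s}^x1/b_j)^{-1}\le s^{-2}\int_{x-s}^xb_j=O(1/s)$.  Hence
\[
\Gamma(x,s):=\exp\Bigl\{-\int_{x-s}^x(y_0+y_1)\Bigr\}=O(\langle s\rangle^{-2}).
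\]
Suppose that $v=O(1)$ and $v'+(y_0+y_1)v=F=O(\eps)$.  Sending $\ell\to\infty$ in
\[
v(x)=\Gamma(x,\ell)v(x-\ell)+\int_0^\ell\Gamma(x,s)F(x-s)\,ds
\]
shows that $v=O(\eps)$.

We apply this twice, using $(y_1-y_0)'+(y_0+y_1)(y_1-y_0)=f'$.  For (a), take
$v=y_1-y_0-f$, so that $F=-(y_0+y_1)f=O(h)$.  The claim about $G$ follows from
the case $\zeta=\lambda$, because $g_\lambda=O(1)$.  For (b), put
$f_2=f-hG(q_0)$ and $Y=Y[y](q_0)$, and take $v=y_1-y_0-hY-f_2$.  By \eqref{Y}
and (a),
\[
F=-h(y_1-y_0)Y-(y_0+y_1)f_2=O(h^2).
\]
Finally, \eqref{N step} follows from the case $y=N$ and \eqref{Taylor}.
\end{proof}

Let $q(t)$ be a white solution.  By \eqref{Duhamel} and part (a),
$G(q^\sharp(s))-G(q^\sharp(t))=O(h)$ for $t\le s\le t+h$.  Using \eqref{Duhamel}
again, we obtain
\begin{equation}\label{increment}
q^\sharp(t+h)-q^\sharp(t)=\bigl(hG(q^\sharp(t))+O(h^2)\bigr)'.
\end{equation}
Translating by $ct$ and applying part (b) gives
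\begin{equation}\label{N increment}
N(q(t+h))=N(q(t))+hV_k(q(t))+O_2(h^2).
\end{equation}
Here the constants are the same for all $t$ and all white solutions.

Conversely, suppose that a jointly measurable process with white noise
marginals obeys \eqref{increment}, uniformly in $t\in\R$ and $0<h\le1$.  Part
(a) shows that $G(q^\sharp(t))$ is Lipschitz in $t$ with values in $L^p(X^0)$.
Summing \eqref{increment} over finer and finer partitions then yields
\eqref{Duhamel}.

\begin{lemma}\label{L:covariant}
If $z\in\C_+\setminus\{\lambda\}$, then $B_z$ and $B_z^{-1}$ map white solutions
to white solutions.  So do translations.
\end{lemma}

\begin{proof}
Since $G$ commutes with translations and with $R$, both translations and the map
$q(t)\mapsto Rq(-t)$ preserve white solutions.  As $B_z^{-1}=RB_zR$, it remains
to verify \eqref{increment} for $B_zq^\sharp(t)$.

Put $q_0=q^\sharp(t)$, $q_1=q^\sharp(t+h)$, $u=u_z(q_0)$, and $\sigma=\Im z$.
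By Lemma~\ref{L:linear}(b), with all functions on the right evaluated at $q_0$,
\[
B_zq_1-B_zq_0=\Bigl(h\Bigl[G+\frac{2u^2}\sigma\Im Y[m_z]\Bigr]+O(h^2)\Bigr)'.
\]
We must show that the expression in square brackets is $G(B_zq_0)$.

Let $D_1,D_2$ be given by \eqref{D} with $\zeta=\lambda$ and
$y=m_\lambda,n_\lambda$, and put $\Pi=(\lambda-z)(\lambda-\bar z)$.  By
\eqref{product},
\[
u(\tilde m_\lambda-\tilde n_\lambda)=\frac\Pi{D_1}-\frac\Pi{D_2}
=\frac{\Pi\,u(m_\lambda-n_\lambda)}{D_1D_2},
\qtq{so}\tilde g_\lambda=\frac{D_1D_2}\Pi\,g_\lambda.
\]
Now insert the formula for $J'$ from \eqref{gJK} into \eqref{Y}, conjugate the
second term, and use \eqref{D}.  This gives
\begin{align*}
u^2\Im Y[m_z]
&=\Im\Bigl\{4k^5g_\lambda\Bigl[\tfrac{(\lambda-z-D_1)(\lambda-z-D_2)}{\lambda-z}
-\tfrac{(\lambda-\bar z-D_1)(\lambda-\bar z-D_2)}{\lambda-\bar z}\Bigr]\Bigr\}\\
&=\Im\Bigl\{8i\sigma k^5g_\lambda\Bigl[\tfrac{D_1D_2}\Pi-1\Bigr]\Bigr\}
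=\tfrac\sigma2\bigl[G(B_zq_0)-G(q_0)\bigr].\qedhere
\end{align*}
\end{proof}

The next lemma yields uniqueness here and convergence in Section~\ref{S:KdV}.

\begin{lemma}\label{L:compare}
Let $T_h$ be a scheme along which $N$ has a derivative $\dot N$, and let
$\Phi_t$ be its flow.  Suppose that, for small $h$, $T_h$ is a product of
translations and maps $B_z^{\pm1}$ with $z\ne\lambda$.  Then every white
solution satisfies
\[
\|N(q(t))-N(\Phi_tq(0))\|_p\le|t|\,\|V_k-\dot N\|_p .
\]
\end{lemma}

\begin{proof}
Put $\ell=\fl{t/h}$ and $a_j=N(T_h^{\ell-j}q(jh))$.  By
Lemma~\ref{L:covariant}, $\hat q=T_h^{\ell-j-1}q$ is a white solution.  So
\eqref{N increment} gives
\[
\|a_{j+1}-a_j\|_p=\bigl\|N(\hat q(jh+h))-N(T_h\hat q(jh))\bigr\|_p
\le h\|V_k-\dot N\|_p+o(h),
\]
uniformly in $j$.  Sum these bounds to estimate $a_\ell-a_0$.  As $h\to0$, we
have $a_\ell\to N(q(t))$ by \eqref{N increment} and $a_0\to N(\Phi_tq(0))$ by
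\eqref{all F}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Hk}]
Let $z\ne\zeta$ lie in a small neighborhood of $\lambda$, and let $q$ be a white
noise.  Use Proposition~\ref{P:algebra} with $y=m_\zeta$.  By \eqref{Mobius},
\begin{equation}\label{small D}
D=(\zeta-z)\frac{m_\zeta-\bar m_z}{\tilde m_\zeta-\tilde n_z}=O(|\zeta-z|).
\end{equation}
Hence $m_\zeta-m_z=O(|\zeta-z|)$, by \eqref{D}.  This holds for every white
noise, and by reflection the same is true of $n_\zeta-n_z$.

Now take $z=\lambda-4k^5h$ and $\zeta=\lambda-8k^5h$, with $h$ small.  These
bounds turn \eqref{small D} into
\[
D=-8ik^5h\,g_\lambda(\tilde q)\,\Im m_\zeta+O(h^2).
\]
On the other hand, \eqref{D} gives $\Im D=(u_\zeta-u_z)\Im m_\zeta$.  Thus
$u_\zeta-u_z=-\frac h2G(\tilde q)+O(h^2)$.  For
$T_h^\sharp=B_\zeta B_z^{-1}$, this says that
\[
T_h^\sharp\tilde q-\tilde q=-2(u_\zeta-u_z)'=\bigl(hG(\tilde q)+O(h^2)\bigr)'.
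\]
So the identity map has derivative $G'$ along the scheme $T_h^\sharp$.  By
Lemma~\ref{L:linear}(b), $N$ has derivative $Y[N]$.  Let $\Phi_t^\sharp$ be the
flow given by Proposition~\ref{P:flow}.  Then \eqref{FTC}, with $F$ the identity
map, says that $\tau_{ct}\Phi^\sharp_tq^0$ is a white solution.

By \eqref{N step}, $N$ has derivative $V_k$ along the scheme
$\tau_{ch}T_h^\sharp$.  Let $\Phi_t^k$ be the flow of this scheme.  By
Lemmas~\ref{L:compare} and~\ref{L:invert}, every white solution, including the
one just constructed, satisfies $q(t)=\Phi_t^kq(0)$ almost surely.
\end{proof}

\section{The KdV flow on the line}\label{S:KdV}

\begin{theorem}[Invariance of white noise]\label{T:main}
There is a flow $\Phi_t$ with the following property.  Let $q^0$ be a white
noise, let $q(t)=\Phi_tq^0$, and let $q_k(t)=\Phi_t^kq^0$ be the white solution
of \eqref{Hk} with initial data $q^0$.  Then for all $T>0$ and $1\le p<\infty$,
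\begin{equation}\label{rate}
\E\sup_{|t|\le T}\bigl\|\langle x\rangle^{-2}\bigl(q_k(t)-q(t)\bigr)\bigr\|_{H^{-1}}^p
\lesssim_{p,T}|k|^{-p/148},
\end{equation}
uniformly over admissible $k$.  For every $t\in\R$, $q(t)$ is a white noise.
\end{theorem}

The approximating solutions named in \cite[Theorem~7.1]{KMV} have
$k=2^ne^{i\pi/8}$.  They are introduced there as time-continuous solutions of
the Duhamel equation that have the white noise law at each time.  They are thus
white solutions, and by Theorem~\ref{T:Hk} they coincide with our $q_k$.  So
\eqref{rate} contains the convergence asserted in \cite{KMV}, and $\Phi_t$ is
the same flow.  The resolvent bounds by which that paper selects solutions of
\eqref{Hk} are neither needed nor reproved here; Theorem~\ref{T:Hk} provides
uniqueness in the class of white solutions instead.

For smooth solutions of \eqref{KdV}, the Weyl functions at $\zeta$ evolve by the
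mKdV equation $\partial_ty=V[y]$, where
\[
V[y]=(-y''+2y^3-6\zeta y)'.
\]
Unlike the right side of \eqref{KdV}, this makes sense for white noise, since
$y=O(1)$.  We prove Theorem~\ref{T:main} by obtaining $V$ as a limit in two
ways.

\begin{proposition}\label{P:consistent}
Fix $\zeta\in\C_+$.  For a white noise $q$ and large admissible $k$,
\[
n_\zeta\bigl(\tau_{2\Re(1/k)}B_{k^2}q\bigr)
=n_\zeta(q)+\tfrac16\Re(k^{-3})\,V[n_\zeta(q)]+O_9(\kappa^{-7/2}).
\]
\end{proposition}

\begin{proof}
Put $z=k^2$, $\theta=k(1-\zeta/k^2)^{1/2}$, and
$P_a=\sum_{j=0}^3(a\partial)^j/j!$.  We first expand a single step
\eqref{step}, under the assumptions
\begin{equation}\label{hyp}
y=O(1),\quad f=k+O(\kappa^{-1/2}),\quad \theta/w=O(1),\quad
\theta/w\notin(-\infty,0]\ \text{ everywhere}.
\end{equation}
Let $\phi$ be the principal logarithm of $w/\theta$.  As $\theta^2=z-\zeta$,
\eqref{step} takes the classical form of the B\"acklund transformation for mKdV:
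\begin{equation}\label{sinh}
\hat y-y=\phi',\qquad \hat y+y=-2\theta\sinh\phi.
\end{equation}

By \eqref{hyp}, $e^\phi=1-y/k+O(\kappa^{-3/2})$ and $e^{-\phi}=O(1)$.  In the
strip $|\Im\phi|\le\pi$ one has $|\phi|\lesssim|e^\phi-1|(1+|e^{-\phi}|)$, so
$\phi=O(\kappa^{-1})$.  The Taylor remainders of order $j$ for $\exp$ and
$\sinh$ are bounded by $|\phi|^j(|e^\phi|+|e^{-\phi}|)=O(\kappa^{-j})$.  Hence
\[
\phi=-\frac yk+O(\kappa^{-3/2})\qtq{and}
\phi=\sinh\phi+\frac{y^3}{6k^3}+O(\kappa^{-7/2}).
\]
The second equation in \eqref{sinh} now shows that $d:=\hat y-y$ is
$O(\kappa^{-1/2})$.  Using both equations and
$\theta^{-1}=k^{-1}+\frac12\zeta k^{-3}+O(\kappa^{-5})$, we find
\[
d=-\frac{y'}k+\frac{(y^3-3\zeta y)'}{6k^3}-\frac{d'}{2k}+O_1(\kappa^{-7/2}).
\]
Substitute this identity into itself twice.  The remaining term in $d$ is
$-d'''/(8k^3)=O_3(\kappa^{-7/2})$, so
\[
d=-\frac{y'}k+\frac{y''}{2k^2}-\frac{y'''}{4k^3}
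+\frac{(y^3-3\zeta y)'}{6k^3}+O_3(\kappa^{-7/2}).
\]
We have shown that \eqref{hyp} implies
\begin{equation}\label{one step}
\hat y=y+O(\kappa^{-1/2})\qtq{and}
\hat y=P_{-1/k}\,y+\frac{V[y]}{12k^3}+O_3(\kappa^{-7/2}).
\end{equation}
The same holds with $\bar k$ in place of $k$ throughout.

Consider the two steps $n_\zeta=y\mapsto y_1\mapsto y_2=\tilde n_\zeta$ from the
proof of Proposition~\ref{P:algebra}.  We check \eqref{hyp} using
\eqref{large k}.  In the first step, $f=m_z$.  Both $w=m_z-n_\zeta$ and $\theta$
lie in $\C_+$, and $|w|\ge\Im m_z$.  So \eqref{hyp} holds, and $y_1=O(1)$.  In
the second step, the parameter is $\bar k$ and
$f=u_z-m_z=\bar k+O(\kappa^{-1/2})$.  By \eqref{step},
$\theta/w=(\tilde n_\zeta+f)/\theta$.  This is $O(1)$, and both numerator and
denominator lie in the lower half-plane.  So \eqref{hyp} holds again.

Put $a=1/k+1/\bar k$.  Combining \eqref{Taylor}, two uses of \eqref{one step},
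and $V[y_1]=V[y]+O_3(\kappa^{-1/2})$, we obtain
\[
\tau_ay_2=P_aP_{-1/\bar k}P_{-1/k}\,y
+\tfrac1{12}\bigl(k^{-3}+\bar k^{-3}\bigr)V[y]+O_9(\kappa^{-7/2}).
\]
The product of the three Taylor polynomials equals $1$ up to terms of degrees
four through nine in $\partial$, whose coefficients are $\lesssim\kappa^{-4}$.
\end{proof}

For small $h$, define $k_h$ by $\arg k_h=\frac\pi8$ and $\Re k_h^{-3}=6h$, and
put
\begin{equation}\label{scheme}
T_h=\tau_{2\Re(1/k_h)}B_{k_h^2}.
\end{equation}
The error in Proposition~\ref{P:consistent} is then $O_9(h^{7/6})$.  So every
$n_\zeta$ has derivative $V[n_\zeta]$ along this scheme.  We define the
\emph{KdV flow} $\Phi_t$ to be the flow that Proposition~\ref{P:flow} associates
with \eqref{scheme}.

\begin{proposition}\label{P:Vk}
Uniformly over admissible $k$, we have $V_k=V[N]+O_3(\kappa^{-1/2})$.
\end{proposition}

\begin{proof}
Use the notation of \eqref{gJK}, with $y=N$ and $\zeta=i$, and let
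$\theta=k(1-\zeta/k^2)^{1/2}$.  Write $w_1=\theta+a_1$ and $w_2=-\theta+a_2$.
By \eqref{large k}, $a_j=-y+O(\kappa^{-1/2})$ and $g=O(\kappa^{-1})$.  From
$(2\theta+a_1-a_2)g=1$ we obtain
\[
\theta g=\tfrac12+O(\kappa^{-3/2}),\qquad
\theta J=-y+O(\kappa^{-1/2}),\qquad
\theta^2g-K=\theta-a_1a_2g.
\]
By \eqref{gJK}, $J''=4\theta^2J+4y(\theta^2g-K)$.  Multiplying by $\theta$ gives
\[
4\theta^3J+4\theta^2y=(\theta J)''+4ya_1a_2\theta g=-y''+2y^3+O_2(\kappa^{-1/2}).
\]
Since $k/\theta=1+O(\kappa^{-2})$ and
$2k^2(1-k^3/\theta^3)=-3\zeta+O(\kappa^{-2})$, it follows that
\begin{align*}
\frac{2k^5}{\theta^2}J+2k^2y
&=\frac{k^5}{2\theta^5}\bigl(4\theta^3J+4\theta^2y\bigr)
+2k^2\Bigl(1-\frac{k^3}{\theta^3}\Bigr)y\\
&=\tfrac12(-y''+2y^3-6\zeta y)+O_2(\kappa^{-1/2}).
\end{align*}
Add the same identity for $\bar k$ and differentiate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Only \eqref{rate} remains to be proved, and we may assume that $p>74$.  For
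fixed $k$, we have $k_h^2\ne k^2$ once $h$ is small.  Thus
Lemma~\ref{L:compare} applies to the scheme \eqref{scheme}.  With
Proposition~\ref{P:Vk}, it gives
\[
\|N(q_k(t))-N(q(t))\|_p\le|t|\,\|V_k-V[N]\|_p\lesssim|t|\kappa^{-1/2}.
\]
Summing \eqref{N increment} over finer and finer partitions, and using
\eqref{FTC}, we also have
\begin{align*}
\|N(q_k(t))-N(q_k(s))\|_p&\le|t-s|\,\|V_k\|_p\lesssim|t-s|,\\
\|N(q(t))-N(q(s))\|_p&\le|t-s|\,\|V[N]\|_p\lesssim|t-s|.
\end{align*}
None of these implicit constants depends on $k$.  Put $d=q_k-q$.  By
Lemma~\ref{L:invert}, for $s,t\in[-T,T]$,
\[
\|d(t)-d(s)\|_{L^p(W)}\lesssim_T\min\{|t-s|,\kappa^{-1/2}\}^{1/37}
\le\kappa^{-1/148}|t-s|^{1/74}.
\]
As $d$ is continuous and $d(0)=0$, Lemma~\ref{L:Kolm} gives \eqref{rate}.
\end{proof}

The next corollary says that $q(t)$ is a green solution of KdV, in the
terminology of \cite{KMV}.

\begin{corollary}[Green solutions]\label{C:green}
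Fix $\zeta=\varkappa^2\in\C_+$.  Almost surely, for all $t\in\R$
simultaneously, $q(t)=\Phi_tq^0$ has a Weyl pair at $\zeta$, and
$g(t)=g_\zeta(q(t))$ satisfies
\[
\frac1{2g(t)}-\frac1{2g(0)}=\Bigl(\int_0^t\frac{q(s)-2\varkappa^2}{g(s)}\,ds\Bigr)'
\]
as tempered distributions.
\end{corollary}

\begin{proof}
Put $m(t)=m_\zeta(q(t))$ and $n(t)=n_\zeta(q(t))$.  By \eqref{FTC}, for each $t$
the identity
\begin{equation}\label{mKdV}
y(t)-y(0)=\int_0^tV[y(s)]\,ds
\end{equation}
holds almost surely with $y=n$.  Proposition~\ref{P:algebra}(a) gives
$RT_hR=T_h^{-1}$, and so $R\Phi_t=\Phi_{-t}R$.  By \eqref{reflect},
$m(t)=-Rn_\zeta(\Phi_{-t}Rq^0)$.  Since $V[-Ry]=RV[y]$, it follows that
\eqref{mKdV} also holds with $y=m$.

Consequently $m$ and $n$ are Lipschitz in $t$ for the norm $\|\cdot\|_p$.  By
Lemmas~\ref{L:invert} and~\ref{L:Kolm}, they have versions that are continuous
in $X^0$.  Almost surely, these versions form a Weyl pair for $q(t)$ at all
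rational $t$.  As this condition is closed, they do so at all $t$.  By Fubini's
theorem, $m^3$ and $n^3$ almost surely belong to $L^1_{\rm loc}(\R;X^0)$.  So
both sides of \eqref{mKdV} are continuous in $t$, and it almost surely holds for
all $t$.

By \eqref{diff}, $w=m-n=1/g$ lies in $H^1_{\rm loc}$ and $w'=-(m+n)w$.
Differentiating again and using \eqref{Ric} gives
$w''=-2(q+\zeta)w+2(m^3-n^3)$.  Thus
\[
(2q-4\zeta)w=-w''+2(m^3-n^3)-6\zeta w\in L^1_{\rm loc}(\R;X^{-2}).
\]
The derivative of the right side is $V[m]-V[n]$.  Subtracting the two cases of
\eqref{mKdV} completes the proof.
\end{proof}

\begin{corollary}[Group property]\label{C:group}
The operators $\mathcal U(t)F=F\circ\Phi_t$ form a strongly continuous
one-parameter unitary group on $L^2(\mu)$.
\end{corollary}

\begin{proof}
Since $\Phi_t$ is a flow, these operators are isometries that obey the group
law, and so they are unitary.  Strong continuity follows from
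Lemma~\ref{L:soft} and the bound $\|\Phi_t-\Id\|_{L^2(W)}\lesssim|t|^{1/37}$
from the proof of Proposition~\ref{P:flow}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CM} S. Cambronero and H. P. McKean,
\emph{The ground state eigenvalue of Hill's equation with white noise potential},
Comm. Pure Appl. Math. \textbf{52} (1999), 1277--1294.

\bibitem{CS} D. A. Croydon and M. Sasada,
\emph{Detailed balance and invariant measures for discrete KdV- and Toda-type systems},
arXiv:2007.06203.

\bibitem{Crum} M. M. Crum,
\emph{Associated Sturm--Liouville systems},
Quart. J. Math. Oxford (2) \textbf{6} (1955), 121--127.

\bibitem{FKV} J. Forlano, R. Killip, and M. Visan,
\emph{Invariant measures for mKdV and KdV in infinite volume},
arXiv:2401.04292.

\bibitem{FL} H. L. Frisch and S. P. Lloyd,
\emph{Electron levels in a one-dimensional random lattice},
Phys. Rev. \textbf{120} (1960), 1175--1189.

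\bibitem{Fyodorov} Y. V. Fyodorov,
\emph{The $N$-channel white-noise Schr\"odinger operator in all three Dyson classes.
I. Explicit stationary admittance distribution, density of states and outgoing
Kontsevich matrix Airy integrals}, arXiv:2611.21067.

\bibitem{Halperin} B. I. Halperin,
\emph{Green's functions for a particle in a one-dimensional random potential},
Phys. Rev. \textbf{139} (1965), A104--A117.

\bibitem{Kechris} A. S. Kechris,
\emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{KMV} R. Killip, J. Murphy, and M. Visan,
\emph{Invariance of white noise for KdV on the line},
Invent. Math. \textbf{222} (2020), 203--282.

\bibitem{KV} R. Killip and M. Visan,
\emph{KdV is well-posed in $H^{-1}$},
Ann. of Math. (2) \textbf{190} (2019), 249--305.

\bibitem{KKZ} X. Kong, S. Kotani, and S. Zhang,
\emph{Global flows for the KdV hierarchy with initial conditions having no
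restriction on Schr\"odinger spectra}, arXiv:2611.29422.

\bibitem{Kotani} S. Kotani,
\emph{Construction of KdV flow I. Tau function via Weyl function},
arXiv:1803.03056.

\bibitem{McKean} H. P. McKean,
\emph{Geometry of KdV (1): Addition and the unimodular spectral classes},
Rev. Mat. Iberoam. \textbf{2} (1986), 235--261.

\bibitem{Miura} R. M. Miura,
\emph{Korteweg--de Vries equation and generalizations. I. A remarkable explicit
nonlinear transformation}, J. Math. Phys. \textbf{9} (1968), 1202--1204.

\bibitem{OY} N. O'Connell and M. Yor,
\emph{Brownian analogues of Burke's theorem},
Stochastic Process. Appl. \textbf{96} (2001), 285--304.

\bibitem{Oh} T. Oh,
\emph{Invariance of the white noise for KdV},
Comm. Math. Phys. \textbf{292} (2009), 217--236.

\bibitem{QV} J. Quastel and B. Valk\'o,
\emph{KdV preserves white noise},
Comm. Math. Phys. \textbf{277} (2008), 707--714.

\bibitem{RY} D. Revuz and M. Yor,
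\emph{Continuous Martingales and Brownian Motion}, 3rd ed., Springer, 1999.

\bibitem{WE} H. D. Wahlquist and F. B. Estabrook,
\emph{B\"acklund transformation for solutions of the Korteweg--de Vries equation},
Phys. Rev. Lett. \textbf{31} (1973), 1386--1390.

\bibitem{ZL} L. Zhang and B. Liu,
\emph{Mixing of the white noise KdV flow on the line}, arXiv:2612.17147.

\end{thebibliography}

\end{document}
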